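\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\one}{\mathsf{1}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\QMod}{\mathrm{QMod}}
\newcommand{\QJ}{\mathrm{QJ}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\tJ}{\widetilde{\mathrm{J}}}

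\begin{document}
\baselineskip=16pt
\parskip=5pt

\title[A modular formula for Gromov--Witten classes]{A modular formula for the Gromov--Witten classes of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a universal formula for the reduced Gromov--Witten classes of K3 surfaces, valid for all curve classes and all insertions. Its coefficients come from quasimodular forms with values in the tautological ring of the moduli space of curves. In particular the classes are tautological, as Buelles showed for primitive curve classes, and they satisfy the cycle-valued multiple cover formula conjectured by Oberdieck--Pandharipande. We also obtain a cycle-valued holomorphic anomaly equation. The proof combines monodromy, Givental--Teleman reconstruction, an averaged degeneration formula and Hecke operators.
\end{abstract}

\maketitle
\setcounter{section}{-1}

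\section{Introduction}

\subsection{Gromov--Witten classes}
Let $S$ be a nonsingular projective K3 surface and let $\beta\in H^2(S,\BZ)$ be a non-zero effective class. The space of stable maps $\Mbar_{g,n}(S,\beta)$ has a reduced virtual class of dimension $g+n$. The forgetful map $\pi$ and the evaluation map $\ev$ turn it into a correspondence\footnote{We assume $2g-2+n>0$. Cohomology has rational coefficients unless indicated otherwise, and $\deg$ is the complex degree.}
\[
\Gamma_{g,n,\beta}=(\pi\times\ev)_*[\Mbar_{g,n}(S,\beta)]^{red}\in H^*(\Mbar_{g,n})\otimes H^*(S^n).
\]
It sends $\alpha\in H^*(\Mbar_{g,n})$ to a class $Z^S_{g,n,\beta}(\alpha)$ on $S^n$. In the other direction it sends $v\in H^*(S^n)$ to the \emph{Gromov--Witten class} $\Omega^S_{g,n,\beta}(v)$ on $\Mbar_{g,n}$.

Both factors have tautological subrings. For $R^*(\Mbar_{g,n})\subset H^*(\Mbar_{g,n})$ see~\cite{FP05}. To describe the other one, let $\one,\pt\in H^*(S)$ be the unit and the point class. A \emph{monomial} $\sigma$ consists of some disjoint pairs in $\{1,\dots,n\}$ and a label $\one$, $x$ or $\pt$ on each remaining element. For $x\in H^2(S)$ we obtain a class $\sigma(x)\in H^*(S^n)$ by placing the diagonal $\Delta_S$ on each pair and the labels on the other factors. The ring $R^*(S^n)$ is the span of the classes $\sigma(\beta)$. We put
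\[
a(\sigma)=\#\{\text{pairs}\}+\#\{\text{labels }\one\},\qquad b(\sigma)=\#\{\text{labels }x\}.
\]

Buelles~\cite{Bu19} proved that for primitive $\beta$ the maps $Z^S_{g,n,\beta}$ and $\Omega^S_{g,n,\beta}$ take tautological classes to tautological classes, and he expected the same for all $\beta$. We describe the dependence of the whole correspondence on $\beta$. Let $\QMod_w$ be the space of quasimodular forms of weight $w$ for $\mathrm{SL}_2(\BZ)$ with rational coefficients. Let $\Delta=q\prod_{k\geq1}(1-q^k)^{24}$, and write $f[h]$ for the coefficient of $q^h$ in a series $f$.

\begin{thm}\label{thm:main}
For all $g$ and $n$ there are forms
\[
\Theta_{g,\sigma}\in R^{2g-3+2a(\sigma)+b(\sigma)}(\Mbar_{g,n})\otimes\frac1\Delta\QMod_{2g+2a(\sigma)},
\]
indexed by the monomials $\sigma$, such that for every $S$ and every $\beta$
\[
\Gamma_{g,n,\beta}=\sum_\sigma\sum_{k\mid\beta}k^{2g-3+2a(\sigma)}\,
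\Theta_{g,\sigma}\Big[\frac{\langle\beta,\beta\rangle}{2k^2}\Big]\otimes\sigma(\beta).
\]
\end{thm}

Thus for fixed $(g,n)$, finitely many tautological classes determine the Gromov--Witten classes in all curve classes. Every hypothesis on $\beta$, $\alpha$ and $v$ in the two theorems of~\cite{Bu19} can be dropped.

\begin{cor}\label{cor:taut}
For every $\beta$, every $\alpha\in H^*(\Mbar_{g,n})$ and every $v\in H^*(S^n)$,
\[
Z^S_{g,n,\beta}(\alpha)\in R^*(S^n),\qquad \Omega^S_{g,n,\beta}(v)\in R^*(\Mbar_{g,n}).
\]
\end{cor}

The first inclusion needs only the monodromy argument in the form given by Oberdieck~\cite{Ob23}. Results like the second are known for the ordinary virtual class of toric varieties~\cite{GP99}, curves~\cite{Ja17}, complete intersections~\cite{ABPZ} and other varieties with good degenerations~\cite{MR25}.

Theorem~\ref{thm:main} has no literal analogue in Chow groups. For a general K3 surface of genus $11$, the correspondence sends $11$ general points to the pointed hyperplane section through them. By Mukai's theorem this is a general point of $\Mbar_{11,11}$, cf.~\cite{PS20}. That space dominates the moduli space of $9$-pointed K3 surfaces of genus $11$, which has positive geometric genus~\cite{Ma19}. By the theorem of Mumford and Roitman, a very general point of $\Mbar_{11,11}$ is therefore not tautological. We do not treat the weaker Chow conjectures mentioned in~\cite{Bu19}.

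\subsection{Multiple covers}
For each $k\mid\beta$ choose a K3 surface $S_k$ and an isometry $\varphi_k\colon H^2(S,\BQ)\to H^2(S_k,\BQ)$ such that $\varphi_k(\beta/k)$ is primitive and effective. Let $\varphi_k$ preserve $\one$ and $\pt$. If there is no such isometry, the $k$-th term below is zero.

\begin{cor}\label{cor:mcf}
For homogeneous $v\in H^*(S^n)$ we have, in $H^*(\Mbar_{g,n})$,
\[
\Omega^S_{g,n,\beta}(v)=\sum_{k\mid\beta}k^{2g-3+\deg v}\,\Omega^{S_k}_{g,n,\varphi_k(\beta/k)}(\varphi_kv).
\]
\end{cor}

This is the K3 case of the cycle-valued conjecture of Oberdieck and Pandharipande~\cite[Sec.~3]{OPa26}. As shown there, it implies the numerical conjecture~\cite[Conj.~C2]{OPa16}. The numerical statement was proved for $\lambda_g$-integrals in~\cite{PT16}. In~\cite{OPa26} it is proved for linear Hodge integrals with point insertions, and it is derived in general from a conjectural GW/PT correspondence in families. For abelian surfaces see~\cite{BC25}.

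\subsection{Holomorphic anomaly}
Let $S$ be elliptic, with section class $B$ and fiber class $F$, and put
\[
\CK_g(v)=\sum_{h\geq-1}\Omega^S_{g,n,B+(h+1)F}(v)\,q^h.
\]
By Theorem~\ref{thm:main} this series lies in $R^*(\Mbar_{g,n})\otimes\frac1\Delta\QMod$ for all $v$. Quasimodular forms are polynomials in $C_2=-\frac1{24}+\sum_{k,l\geq1}kq^{kl}$ with modular coefficients, and we write $\partial=d/dC_2$. We denote non-separating gluing maps by $\iota$ and separating ones by $j$.

\begin{thm}\label{thm:hae}
Let $(g,n)\neq(1,1)$ and $v=(v_1,\dots,v_n)$ with $v_i\in\{F,\pt\}$. Then
\begin{align*}
\partial\CK_g(v)={}&2\,\iota_*\CK_{g-1}(v,F,\one)+48\,j_*\big(\CK_{g-1}(v,F)\times[\Mbar_{1,1}]\big)\\
&-2\sum_{i:\,v_i=\pt}\psi_i\,\CK_g(v_1,\dots,v_{i-1},F,v_{i+1},\dots,v_n).
\end{align*}
\end{thm}

The forms $\Theta_{g,\sigma}$ will be constructed from these series. A modular form of weight $w$ is fixed by its coefficients up to $q^{w/12}$. So if $v$ contains $a$ point classes, the recursion determines $\CK_g(v)$ from the primitive classes with $\langle\beta,\beta\rangle\leq(g+a)/3-2$.

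After integration against tautological classes, quasimodularity of $\CK_g$ is due to Maulik, Pandharipande and Thomas~\cite{MPT10}, and the anomaly equation to Oberdieck and Pixton~\cite{OPi18}. Bae and Buelles~\cite{BB20} extended both numerical results to divisibility two. Cycle-valued statements on $\Mbar_{g,n}(\BP^1,1)$ are Conjectures~C and~D of~\cite{OPi18}. We work on $\Mbar_{g,n}$, and we prove the anomaly equation only for the insertions above.

\subsection{Outline}
In Section~\ref{sec:mon} we use monodromy, as in~\cite{Bu19,Ob23}, to reduce Theorem~\ref{thm:main} to two propositions about the insertions $F$ and $\pt$. Section~\ref{sec:res} treats the rational elliptic surface $R$. We start from the numerical theorem of~\cite{OPi19} and lift it to cycles by Teleman's theorem, a method used for elliptic orbifold lines in~\cite{MRS18}. In Section~\ref{sec:imprim} we study the degeneration
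\[
S\rightsquigarrow R\cup_ER
\]
of~\cite{MPT10} in imprimitive classes. The degeneration formula then depends on torsion points of $E$, as it does for abelian surfaces~\cite{BC25}. The main point is that an average over these torsion points is a Jacobi form, and that this forces the multiple cover formula. Hecke operators were related to that formula in~\cite{BB20}. Section~\ref{sec:prim} gives an explicit expression for the primitive series and proves Theorem~\ref{thm:hae}.

\section{Monodromy}\label{sec:mon}

\subsection{Deformation invariance}
Let $V=H^2(S,\BC)$, and let $\Orth(V)$ act on $H^*(S^n,\BC)$ fixing $\one$ and $\pt$. The class $\Gamma_{g,n,\beta}$ is constant in families on which $\beta$ stays algebraic. We need three standard consequences; see \cite[proof of Thm.~1.1]{Ob23} and \cite[Prop.~3]{PY16}.
\begin{enumerate}
\item Pairs $(S,\beta)$ with the same square and the same divisibility are deformation equivalent. Hence an isometry identifies their curve classes and their correspondences.
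\item The monodromy of $(S,\beta)$ is Zariski dense in the stabilizer $\Orth(V)_\beta$. Hence this group fixes $\Gamma_{g,n,\beta}$.
\item If $\beta$ is a multiple of a primitive class of square less than $-2$, then $\Gamma_{g,n,\beta}=0$.
\end{enumerate}

We also use the splitting rules for the reduced class~\cite[Sec.~7]{MPT10}, \cite[Sec.~3]{OPa26}. Pull-back by $\iota$ inserts $\Delta_S$, pull-back by a forgetful map inserts $\one$, and the divisor equation holds. Under pull-back by $j$, one side carries the reduced class and the other the ordinary class of constant maps. The ordinary Gromov--Witten classes of $S$ vanish in non-zero curve classes. For constant maps they equal
\begin{equation}\label{eq:const}
\int_S\prod v_i\quad(g=0),\qquad 24\int_S\pt\prod v_i\quad(g=1),\qquad 0\quad(g\geq2).
\end{equation}

\subsection{Invariant theory}
An invariant class can be recovered from its pairings with monomials in one isotropic vector. For a monomial $\sigma'$ put
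\[
a^*(\sigma')=\#\{\text{pairs}\}+\#\{\text{labels }\pt\}.
\]

\begin{lemma}\label{lem:inv}
Let $u\in H^*(S^n,\BC)$ be fixed by $\Orth(V)_\beta$. Let $y\in V$ be isotropic with $\langle\beta,y\rangle\neq0$. Then
\[
u_{\sigma'}=\langle\beta,y\rangle^{-b(\sigma')}\int_{S^n}u\cdot\sigma'(y)
\]
is independent of $y$. There are $c_{\sigma\sigma'}\in\BQ$, depending only on $n$, such that
\[
u=\sum_{\sigma,\sigma'}c_{\sigma\sigma'}\,u_{\sigma'}\Big(\frac{\langle\beta,\beta\rangle}2\Big)^{e}\sigma(\beta).
\]
The sum is over pairs with $e=a(\sigma)-a^*(\sigma')=\frac12(b(\sigma')-b(\sigma))\geq0$.
\end{lemma}

\begin{proof}
The class $u$ defines an equivariant regular map from the orbit of $\beta$ to $H^*(S^n,\BC)$. The orbit is the quadric $\langle x,x\rangle=\langle\beta,\beta\rangle$, with the origin removed in the isotropic case. The quadric is normal of dimension $21$, so the map is polynomial. Every polynomial on the quadric has a unique harmonic extension to $V$. Therefore $u$ is the value at $\beta$ of an equivariant harmonic polynomial map.

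Let $\mathcal H_b\subset\mathrm{Sym}^bV$ be the traceless tensors and let $x^{[b]}$ be the projection of $x^{\otimes b}$ to $\mathcal H_b$. The representations $\mathcal H_b$ are irreducible, pairwise distinct and defined over $\BQ$. Choose a rational basis $\phi_{b,i}$ of the equivariant maps $\mathcal H_b\to H^*(S^n,\BC)$, each with image in one degree. We have shown that
\[
u=\sum_{b,i}u_{b,i}\,\phi_{b,i}(\beta^{[b]})
\]
for some numbers $u_{b,i}$. Since $y$ is isotropic, $y^{[b]}=y^{\otimes b}$ and $\langle\beta^{[b]},y^{[b]}\rangle=\langle\beta,y\rangle^b$. The class $\sigma'(y)$ is the image of $y^{[b(\sigma')]}$ under an equivariant map. Schur's lemma now gives the first claim.

By complete reducibility there are rational equivariant maps $\phi^\vee_{b,i}$, dual to the $\phi_{b,i}$ under the Poincar\'e pairing. They satisfy
\[
\int u\cdot\phi_{b,i}^\vee(y^{[b]})=u_{b,i}\langle\beta,y\rangle^b.
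\]
The inverse of the form on $V$ is $\Delta_S-\one\otimes\pt-\pt\otimes\one$. So by the first fundamental theorem for $\Orth(V)$, the map $x\mapsto\phi_{b,i}(x^{[b]})$ is a rational combination of the maps $\langle x,x\rangle^e\sigma(x)$ with $2e+b(\sigma)=b$. Likewise $\phi^\vee_{b,i}(y^{[b]})$ is a combination of the $\sigma'(y)$ with $b(\sigma')=b$. The degrees are complementary, which means $2a(\sigma)+b(\sigma)=2a^*(\sigma')+b(\sigma')$. This proves the formula.
\end{proof}

\subsection{Basic classes}
By Lemma~\ref{lem:inv} and (1), the class
\[
N_{g,a,b}(h,d)=\langle\beta,y\rangle^{-b}\,\Omega^S_{g,a+b,\beta}(\pt^{\otimes a}\otimes y^{\otimes b})
\]
depends only on $h=\langle\beta,\beta\rangle/2$ and the divisibility $d$ of $\beta$. It is defined whenever $d^2\mid h$, where we set it to zero for $h<-d^2$ in agreement with (3). Note that $\sum_hN_{g,a,b}(h,1)q^h=\CK_g(\pt^{\otimes a}\otimes F^{\otimes b})$.

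\begin{prop}\label{prop:imprim}
We have $N_{g,a,b}(h,d)=\sum_{k\mid d}k^{2g-3+2a}N_{g,a,b}(h/k^2,1)$.
\end{prop}

\begin{prop}\label{prop:prim}
The series $\CK_g(\pt^{\otimes a}\otimes F^{\otimes b})$ lies in $R^*(\Mbar_{g,a+b})\otimes\frac1\Delta\QMod_{2g+2a}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma'$ have $r$ pairs, $a$ labels $\pt$ and $b$ labels $x$. The class $\langle\beta,y\rangle^{-b}\Omega^S_{g,n,\beta}(\sigma'(y))$ is obtained from $N_{g+r,a,b+3}(h,d)$ as follows. Pull back by $r$ non-separating gluing maps to insert the diagonals. Pull back by forgetful maps to insert the units. Then remove three insertions $y$ by the divisor equation and reorder the markings. These operations are linear, do not depend on $\beta$, and preserve tautological classes. By the two propositions the class therefore equals
\[
\sum_{k\mid\beta}k^{2g-3+2a^*(\sigma')}f_{\sigma'}[h/k^2]\quad\text{for some}\quad f_{\sigma'}\in R^*(\Mbar_{g,n})\otimes\frac1\Delta\QMod_{2g+2a^*(\sigma')}.
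\]
Define
\[
\Theta_{g,\sigma}=\sum_{\sigma'}c_{\sigma\sigma'}\Big(q\frac d{dq}\Big)^ef_{\sigma'}.
\]
The operator $q\frac d{dq}$ preserves $\frac1\Delta\QMod$ and raises the weight by $2$. Apply Lemma~\ref{lem:inv} to $\Gamma_{g,n,\beta}$ and use $h^e=k^{2e}(h/k^2)^e$. This gives the formula. The degree of $\Theta_{g,\sigma}$ is dictated by the reduced dimension.
\end{proof}

Corollary~\ref{cor:taut} is immediate. For Corollary~\ref{cor:mcf}, write $\sigma(\beta)=k^{b(\sigma)}\sigma(\beta/k)$ and note that only monomials with $2a(\sigma)+b(\sigma)=\deg v$ pair with $v$.

\section{Rational elliptic surfaces}\label{sec:res}

\subsection{Jacobi forms}
We follow~\cite[Sec.~1]{OPi19}. Let $L$ be one of the positive definite lattices $E_8$ and $E_8\oplus E_8$. Put $q=e^{2\pi i\tau}$ and $\zeta^\lambda=e^{2\pi i\lambda\cdot\mathbf z}$ for $\lambda\in L$ and $\mathbf z\in L\otimes\BC$. Let $\J_{w,m}$ be the space of quotients $f/\Delta^k$, where $k\in\frac m{16}\operatorname{rk}L+\BZ$ and $f$ is a weak Jacobi form for $L$ of weight $w+12k$ and index $m$. Define $\QJ_{w,m}$ in the same way from quasi-Jacobi forms. We obtain bigraded rings
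\[
\J\subset\tJ=\J[C_2]\subset\QJ,
\]
and $\partial=d/dC_2$ extends to a derivation of $\QJ$.

A formal series $\sum c(h,\lambda)q^h\zeta^\lambda\in\BC[L]((q^{1/2}))$ is \emph{periodic of index $m$} if its coefficients are invariant under
\begin{equation}\label{eq:transl}
(h,\lambda)\mapsto\big(h+\lambda\cdot\lambda'+\tfrac m2\lambda'^2,\ \lambda+m\lambda'\big),\qquad\lambda'\in L.
\end{equation}
The periodic elements of $\QJ_{w,m}$ are exactly those of $\tJ_{w,m}$ \cite[Sec.~1.3]{OPi19}. For $m\geq1$ a periodic series has a theta decomposition
\[
\sum_{\kappa\in L/mL}f_\kappa(q)\,\theta_\kappa,\qquad\theta_\kappa=\sum_{\lambda\in\kappa}q^{\lambda^2/2m}\zeta^\lambda.
\]
For every fixed $\tau$ the $\theta_\kappa$ are linearly independent functions of $\mathbf z$. For $m=1$ there is only one, which we call $\theta_L$.

\subsection{Genus zero}
Let $R$ be a rational elliptic surface with irreducible fibers. Let $B$ be a section, $F=c_1(R)$ the fiber class, and $W=B+\frac12F$. We write curve classes as
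\[
\beta=mW+hF+\lambda,\qquad\lambda\in\{B,F\}^\perp=E_8(-1),
\]
so that $\langle\beta,\beta\rangle=2mh-\lambda^2$. We call $m$ the degree of $\beta$ and set $Q^\beta=s^mq^h\zeta^\lambda$. The power of $s$ will always record the index. Translations by sections act on curve classes by~\eqref{eq:transl} and fix $\one$, $F$ and $\pt$. We give weight $0$ to $\one$ and $F$, weight $1$ to $E_8(-1)$, and weight $2$ to $W$ and $\pt$.

Let $\langle\cdots\rangle_0$ denote genus zero invariants summed against $Q^\beta$, and let $\bullet$ be the small quantum product. Define operators on $H^*(R)$ by
\begin{gather*}
\sX v=F\bullet v,\qquad\sH v=(\deg v-1)v,\qquad Uv=\langle v,\one\rangle F+\langle v,F\rangle\one,\\
\sS_0=\mathrm{id},\qquad\langle\sS_kv,v'\rangle=\langle\tau_{k-1}(v),v'\rangle_0\quad(k\geq1),\qquad A=2[U,\sS_1].
\end{gather*}
The operators $\sH$ and $A$ are skew-adjoint, and $A\one=0$. Non-zero classes of degree $0$ have negative virtual dimension in genus zero, so they do not contribute.

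\begin{thm}[{Oberdieck--Pixton \cite[Sec.~3 and 5.3]{OPi19}}]\label{thm:OP}
The series $\langle v_1,v_2,v_3\rangle_0$ lies in $\QJ$ and has weight $\sum\operatorname{wt}(v_i)-2$. Moreover
\[
\partial\langle v_1,v_2,v_3\rangle_0=\langle Av_1,v_2,v_3\rangle_0+\langle v_1,Av_2,v_3\rangle_0+\langle v_1,v_2,Av_3\rangle_0.
\]
\end{thm}

This is their numerical anomaly equation for $(g,n)=(0,3)$. The splittings which separate $v_i$ from the other two markings give $2U\sS_1v_i$. The term $-2\tau_1(Uv_i)$ gives $-2\sS_1Uv_i$ by topological recursion. The other splittings vanish by the string equation.

By~\cite{BL00} the invariants $n_\beta$ of the classes of degree one have generating series
\[
\phi=\langle F,F\rangle_0=\sum_{m=1}n_\beta Q^\beta=s\,\theta_{E_8}\Delta^{-1/2}.
\]
For a divisor class $y$ let $\partial_yQ^\beta=\langle y,\beta\rangle Q^\beta$. We claim that
\begin{equation}\label{eq:comm}
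\partial_y\sX=(y\bullet)+[y\bullet,\sH],\qquad[A,\sH]=2[U,\sX],\qquad\partial\sX+[A,\sX]=2\phi\cdot\mathrm{id}.
\end{equation}
Indeed, the $Q^\beta$-coefficient $\sS^\beta$ of $\sS_1$ has degree $1-m$, so $\sS^\beta+[\sS^\beta,\sH]=m\sS^\beta$. The divisor equation says $(y\bullet)=(y\cup)+\partial_y\sS_1$. These two facts give the first identity. Together with $[U,\sH]=U$ and $[U,F\cup]=0$ they give the second. The third follows from Theorem~\ref{thm:OP} and $AF=2\phi\cdot\one$.

\subsection{The discriminant}
Let $u_1,\dots,u_{12}$ be the eigenvalues of $\sX$, and put $D=\prod_{i<j}(u_i-u_j)^2$.

\begin{lemma}\label{lem:disc}
\textup{(i)} We have $D\in\J_{0,132}$, and for no $\tau$ does $D$ vanish identically in $\mathbf z$.

\textup{(ii)} Let $f$ be a periodic formal series of index $m\geq1$. If $D^kf\in\QJ_{w,m+132k}$ for some $k$, then $f\in\tJ_{w,m}$.
\end{lemma}

\begin{proof}
(i) By Theorem~\ref{thm:OP} and the dimension constraint, $D\in\QJ_{0,132}$. Translations conjugate $\sX$, so $D$ is periodic. The discriminant of a matrix is unchanged by conjugation and by adding scalars. Hence $\partial D=0$ by~\eqref{eq:comm}, and $D\in\J$.

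To see that $D\neq0$ we use the limit of Bayer~\cite{Ba04}. On $\BP^2$ the operator $c_1\bullet$ has distinct eigenvalues. Suppose this holds for a blow-up $Y$ of $\BP^2$, and blow up one more point, with exceptional class $\mathsf e$. Record the class $\beta_0-k\mathsf e$ by $Q^{\beta_0}x^k$. The invariants with $k=0$ are those of $Y$, and for $k<0$ only the class $\mathsf e$ contributes~\cite{GP98}. So the $(\mathsf e,\mathsf e)$-entry of $c_1\bullet$ has a simple pole at $x=0$, all other entries are regular, and the $H^*(Y)$-block specializes to the operator of $Y$. Thus one eigenvalue has a pole and the others specialize to those of $Y$. They are again distinct. After nine steps we get $D\neq0$.

Since $F^2=0$, we have $F\bullet F=\sum_{m=1}n_\beta Q^\beta\beta+c\cdot\one$ for some series $c$. Consider the holomorphic vector field $\xi=\sum_{m=1}n_\beta Q^\beta\partial_\beta$ in the variables $(s,\tau,\mathbf z)$. By the first identity in~\eqref{eq:comm}, $\partial_yu_i$ is the eigenvalue of $y\bullet$ on the $i$-th eigenline. Hence $\xi u_i=u_i^2-c$, and
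\[
\xi D=22\operatorname{tr}(\sX)\,D.
\]
On the other hand $\xi q=\phi q$, and $\phi$ does not vanish identically on any hypersurface $\tau=\tau_0$. If $D$ vanished there to order $k\geq1$, then $\xi D$ would vanish to order exactly $k-1$. This contradicts the displayed equation.

(ii) The series $D^kf$ is periodic, so $D^kf=\sum_{i=0}^rC_2^iG_i$ with $G_i\in\J$. Insert the theta decomposition of $f$ and compare coefficients of $\zeta^\lambda$. We obtain a linear system for the $f_\kappa$, whose entries are Laurent series in $q^{1/2m}$ converging for $0<|q|<1$. By (i) the functions $D^k\theta_\kappa$ are independent for every $\tau$, so the system has full rank at every $\tau$. Cramer's rule shows that the $f_\kappa$ converge for $0<|q|<1$. Thus $f$ is holomorphic.

Put $f_i=G_i/D^k$. Apply to $f$ an element of $\mathrm{SL}_2(\BZ)$ with bottom row $(1,l)$. We find that
\[
\sum_{i=0}^r\Big(C_2-\frac1{4\pi\sqrt{-1}\,(\tau+l)}\Big)^if_i
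\]
is holomorphic. For $l=0,\dots,r$ this is a Vandermonde system, invertible for all $\tau$. So each $f_i$ is holomorphic. It satisfies the Jacobi transformation laws, and its theta coefficients are meromorphic at $q=0$, again by Cramer's rule. Hence $f_i\in\J$.
\end{proof}

\subsection{Reconstruction}
Let $\Omega_g(v)=\sum_\beta\Omega^R_{g,n,\beta}(v)Q^\beta$, defined with the ordinary virtual class.

\begin{prop}\label{prop:R}
\textup{(i)} The class $\Omega_g(v_1,\dots,v_n)$ lies in $R^*(\Mbar_{g,n})\otimes\QJ[D^{-1}]$ and has weight $2g-2+\sum\operatorname{wt}(v_i)$. Moreover
\begin{equation}\label{eq:haeR}
\begin{split}
\partial\Omega_g(v)={}&\sum_i\Omega_g(\dots,Av_i,\dots)-2\sum_i\psi_i\,\Omega_g(\dots,Uv_i,\dots)\\
&+2\,\iota_*\Omega_{g-1}(v,F,\one)+2\sum j_*\big(\Omega_{g_1}(v_I,F)\times\Omega_{g_2}(v_J,\one)\big),
\end{split}
\end{equation}
where the last sum is over ordered stable splittings.

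\textup{(ii)} Suppose that $a$ of the $v_i$ equal $\pt$ and the others equal $F$. For $m\geq1$, the coefficient of $s^m$ in $\Omega_g(v)$ lies in $R^*(\Mbar_{g,n})\otimes\tJ_{2g-2+2a,m}$. The same holds if arbitrary powers of the cotangent classes on $\Mbar_{g,n}(R,\beta)$ are inserted.
\end{prop}

\begin{proof}
(i) We work over an algebraic closure of the fraction field of our ring of series. Since $D\neq0$, the homogeneous cohomological field theory $\Omega$ is semisimple. Let $\omega$ be its topological part. Teleman's theorem~\cite{Te12}, in the form of \cite[Sec.~2 and 3]{PPZ15}, states that $\Omega=\sR.\omega$. Here the dot is the unit-preserving action by Givental's graph sum, and $\sR=\sum_k\sR_kz^k$ is given by
\begin{equation}\label{eq:rec}
\sR_0=\mathrm{id},\qquad[\sR_{k+1},\sX]=(k+\sH)\sR_k.
\end{equation}
In particular $\Omega$ is tautological.

Let $P_i$ be the eigenprojectors of $\sX$. Since $\sH$ is skew, $P_i\sH P_i=0$. Equation~\eqref{eq:rec} gives $P_i\sR_{k+1}P_j$ for $i\neq j$ after division by $u_j-u_i$. The diagonal part of the next equation then gives $P_i\sR_{k+1}P_i$. So the solution is determined by $\sR_0$. It is symmetric in the $u_i$, and therefore has entries in $\QJ[D^{-1}]$. The operators $\sX$ and $\sH$ preserve the total weight, hence so does $\sR$. In the graph sum a vertex of genus $g'$ contributes weight $2g'-2$ and an edge contributes weight $2$. This proves the first claim.

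Extend $\nabla=\partial+A$ to tensors. It annihilates the unit, the pairing and, by Theorem~\ref{thm:OP}, the quantum product. Hence $\nabla\omega=0$. By~\eqref{eq:comm}, $\nabla\sX$ is scalar and $\nabla\sH=2[U,\sX]$. So $\nabla\sR$ solves
\[
[Y_{k+1},\sX]=(k+\sH)Y_k+2[U,\sX]\sR_k,\qquad Y_0=0.
\]
The series $2zU\sR$ solves the same system, because $[U,\sH]=U$. By uniqueness $\nabla\sR=2zU\sR$. Therefore $\nabla\Omega$ is the derivative of $e^{2\epsilon zU}.\Omega$ at $\epsilon=0$. This derivative has leg term $-2\psi U$ and edge term $2(F\otimes\one+\one\otimes F)$. It has no translation term, since $U\one=0$. This is~\eqref{eq:haeR}.

(ii) By the ancestor--descendent relation~\cite{KM98}, a descendent insertion $\tau_k(v_i)$ may be replaced by $\sum_{l=0}^k\psi_i^{k-l}\sS_lv_i$, with $\psi_i$ taken on $\Mbar_{g,n}$. The divisor equation and topological recursion give
\[
s\frac d{ds}\sS_l=\sX\,\sS_{l-1}-\sS_{l-1}\circ(F\cup).
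\]
For $l\geq1$ the operator $\sS_l$ is divisible by $s$. By induction it has entries in $\QJ$ and preserves the total weight. So the series in question has coefficients in $\QJ[D^{-1}]$ of the stated weight. It is periodic, because translations fix $F$ and $\pt$. Now apply Lemma~\ref{lem:disc}(ii).
\end{proof}

\subsection{Relative classes}
From now on an unstable space $\Mbar_{g,n}$ is a point, and gluing maps include stabilization. We need two facts about an elliptic curve $E$. Its series of Gromov--Witten classes $\Omega^E_g(\eta_1,\dots,\eta_n)$ is tautological~\cite{Ja17}. It is also quasimodular of weight $2g-2+\sum\deg_{\mathbb R}\eta_i$ \cite[Thm.~2, Cor.~1]{OPi18}.

Let $E\subset R$ be a smooth fiber and let $\mu=(\mu_1,\dots,\mu_\ell)$ be an ordered partition of $m\geq1$. Let $v$ be as in Proposition~\ref{prop:R}(ii). Push forward
\[
\ev^*v\cap[\Mbar_{g,n}(R/E,\beta,\mu)]^{vir}
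\]
to $\Mbar_{g,n+\ell}\times E^\ell$, and sum against $q^h\zeta^\lambda$ over all $\beta$ of degree $m$. Call the result $\rho_{g,\mu}(v)$.

\begin{lemma}\label{lem:rel}
The contraction of $\rho_{g,\mu}(v)$ with any class in $H^i(E^\ell)$ lies in $H^*(\Mbar_{g,n+\ell})\otimes\tJ_{2g-2+2a+i,m}$.
\end{lemma}

\begin{proof}
We adapt the triangularity argument of~\cite{MP06}, keeping track of the relative markings. Call a series of classes on $\Mbar_{g,n+k}\times E^k$ \emph{good} if it has the stated property. We use lexicographic induction on $(m,g)$. By the divisor equation for $F$ we may assume $n\geq3$.

Let $\nu=(\nu_1,\dots,\nu_k)$ be positive integers with sum at most $m$, and put $r(\nu)=\sum(\nu_i-1)$. Complete $\nu$ by parts equal to $1$ to a partition $\mu$ of $m$. Let $\bar\rho_\nu$ be the push-forward of $\rho_{g,\mu}(v)$ which forgets the added parts. We show that $\bar\rho_\nu$ is good by descending induction on $r(\nu)$ and then ascending induction on $k$.

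Consider the absolute class of $R$ with insertions $v$ and $\tau_{\nu_i-1}(\eta_i)$ for $1\leq i\leq k$, where $\eta_i\in H^*(E)$ is pushed forward to $R$. This push-forward sends the unit to $F$, odd classes to zero, and the point class to $\pt$. As a function of the $\eta_i$, the absolute class is therefore good by Proposition~\ref{prop:R}(ii). Apply the degeneration formula~\cite{Li02} to
\[
R\rightsquigarrow R\cup_E(E\times\BP^1),
\]
with $v$ on $R$ and the $\eta_i$ on a fiber of $E\times\BP^1\to\BP^1$.

By the product formula~\cite{LQ18}, a vertex on $E\times\BP^1$ contributes a class $\Omega^E$ times a class independent of $q$. An edge contributes the diagonal of $E$, which has real degree $2$. So the weights add up correctly. If there are several vertices on $R$, each has degree less than $m$. These terms are good by induction, and so are the terms with one vertex on $R$ of genus less than $g$.

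In the remaining terms, $\rho_{g,\mu}(v)$ is glued to $\ell$ rational caps. Each cap is constant in $E$ and totally ramified of degree $\mu_l$ over $\BP^1$. Let $I_l\subset\{1,\dots,k\}$ be the markings on the $l$-th cap. Its class for $\BP^1$ has dimension
\[
\mu_l-1-\sum_{i\in I_l}(\nu_i-1).
\]
Hence $r(\mu)\geq r(\nu)$. Terms with $r(\mu)>r(\nu)$ are good by induction. If $r(\mu)=r(\nu)$, all these dimensions are zero and unmarked caps have degree $1$. The term is then obtained from $\bar\rho_{\nu'}$ by gluing constant classes and repeating coordinates in $E$, where $\nu'$ lists the degrees of the marked caps. We have $r(\nu')=r(\nu)$. If some cap carries two markings, then $\nu'$ is shorter than $\nu$ and the term is good. Otherwise the term is a positive multiple of $\bar\rho_\nu$, since the cap invariant $\langle\tau_{d-1}(\mathrm{pt})\,|\,d\rangle$ equals $1/d!$ \cite{OkP06}. Thus $\bar\rho_\nu$ is good.
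\end{proof}

\section{Imprimitive classes}\label{sec:imprim}

Fix $g,a,b$, and put $n=a+b$ and $v=\pt^{\otimes a}\otimes F^{\otimes b}$. Let $L=E_8\oplus E_8$. For $k^2\mid h$ define classes $M_k(h)$ by M\"obius inversion:
\[
N_{g,a,b}(h,d)=\sum_{k\mid d}M_k(h).
\]
Proposition~\ref{prop:imprim} then says that
\begin{equation}\label{eq:goal}
M_k(k^2h)=k^{2g-3+2a}M_1(h).
\end{equation}
For $m\geq1$ consider the series
\[
\Phi_m=\sum_{h\in\BZ,\ \lambda\in L}\ \sum_{k\mid(m,h,\lambda)}k^{-2}M_k\big(mh-\tfrac12\lambda^2\big)\,q^h\zeta^\lambda.
\]
The proof has five steps.
\begin{enumerate}
\item Construct degenerations to unions of two rational elliptic surfaces.
\item Find the curve class and its divisibility on the smooth fibers.
\item Apply the degeneration formula.
\item Average, and conclude that $\Phi_m$ has coefficients in $\tJ$.
\item Compare $\Phi_m$ with a Hecke transform of $\Phi_1$.
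\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:imprim}]
\noindent{\bf Step 1.} Fix an elliptic curve $E=\mathrm{Pic}^0(E)$. Let $\BT=\mathrm{Hom}(L,E)$, and let $\BT^\circ$ be the open set of homomorphisms which vanish on no root. A point $\chi\in\BT^\circ$ gives two marked rational elliptic surfaces $R_1,R_2$ with irreducible fibers and with $E$ as a fiber. They are chosen so that
\[
\lambda_1|_E-\lambda_2|_E=\chi(\lambda)\qquad\text{for all }\lambda=(\lambda_1,\lambda_2)\in L.
\]
Each is the blow-up of a plane in the nine points of a cubic model of $E$ prescribed by these restrictions. So they vary algebraically with $\chi$. Put $X_\chi=R_1\cup_ER_2$.

Fix $(m,h,\lambda)$ with $m\geq1$. We assume for now that $\lambda$ is not an integer multiple of a root; in particular $\lambda\neq0$. Then every component of the smooth divisor
\[
K_\lambda=\{\chi\in\BT:\chi(\lambda)=0\}
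\]
meets $\BT^\circ$. Choose $\chi\in K_\lambda\cap\BT^\circ$ and a smooth curve $T\subset\BT^\circ$ which meets $K_\lambda$ only at $\chi$, transversally.

After shrinking $T$, the two surfaces have Weierstrass equations over the two lines of the conic $z_1z_2=0$ in $\BP^2$, and the equations agree at the node. Extend their coefficients to forms of degrees $4$ and $6$ on $\BP^2$, and restrict to the conics $z_1z_2=tz_0^2$. We obtain a projective family
\[
\mathcal X\to T\times\mathbb A^1.
\]
Near $o=(\chi,0)$ its fibers with $t\neq0$ are smooth elliptic K3 surfaces, and along the double curve it has the local form $z_1z_2=t$. The classes $F$ and $\pt$ extend over $\mathcal X$, and each may be placed on either component.

\vspace{8pt}
\noindent{\bf Step 2.} Let $\mathcal B$ be a small contractible analytic neighborhood of $o$, and let $S$ be a smooth fiber over $\mathcal B$. The collapsing map $S\to X_\chi$ has circle fibers over $E$. Its Leray sequence is
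\[
0\to H^0(E,\BZ)\to H^2(X_\chi,\BZ)\to H^2(S,\BZ)\to H^1(E,\BZ).
\]
So the image $\Lambda$ of $H^2(X_\chi,\BZ)$ is primitive in $H^2(S,\BZ)$. The kernel is generated by the class of a component of $t=0$, which restricts to $\pm(F,-F)$. The Mayer--Vietoris sequence gives
\[
0\to H^1(E,\BZ)\to\Lambda\to\BZ^2\oplus L\to0.
\]
A class with restrictions $\beta_i=mW+h_iF+\lambda_i$ maps to $(m,h_1+h_2,\lambda)$. Its square is $2m(h_1+h_2)-\lambda^2$. The sublattice $H^1(E,\BZ)$ is primitive of rank two and orthogonal to $\Lambda$, so it equals $\Lambda^\perp$. It follows that the classes on $S$ which push forward to $\beta_1+\beta_2\in H_2(X_\chi,\BZ)$, where $h_1+h_2=h$, are exactly the lifts of $(m,h,\lambda)$ to $\Lambda$.

The groups $H^2(\mathcal O)$ of the fibers form a line bundle on $\mathcal B$. Each $c\in\Lambda$ defines a holomorphic section $\wp_c$, which vanishes where $c$ is algebraic. Along $t=0$ the bundle is $H^1(E,\mathcal O_E)$. By the exponential sequence, if $c$ lifts $(m,h,\lambda)$, then $\wp_c$ reduces there modulo $H^1(E,\BZ)$ to $\pm(\beta_1|_E-\beta_2|_E)$. Since $\chi(\lambda)=0$, there is a unique lift $\tilde\beta$ with $\wp_{\tilde\beta}(o)=0$. The periods of $H^1(E,\BZ)$ form a lattice at $o$. So after shrinking $\mathcal B$, no other lift is algebraic anywhere on $\mathcal B$. By transversality we may take $\mathcal B$ to be a bidisc with coordinates $\wp_{\tilde\beta}$ and $t$.

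Uniqueness of the lift and primitivity of $\Lambda$ give
\begin{equation}\label{eq:div}
k\mid\tilde\beta\quad\Longleftrightarrow\quad k\mid(m,h,\lambda)\ \text{ and }\ \chi(\lambda/k)=0.
\end{equation}
From now on $S$ is a smooth fiber over the disc $\mathcal Z=\{\wp_{\tilde\beta}=0\}$. If $d$ is the divisibility of $\tilde\beta$, then
\begin{equation}\label{eq:fiber}
\Omega^S_{g,n,\tilde\beta}(v)=m^b\,N_{g,a,b}\big(mh-\tfrac12\lambda^2,d\big).
\end{equation}
Indeed $\langle\tilde\beta,F\rangle=m>0$. If $\tilde\beta/d$ has square at least $-2$, then $\tilde\beta$ is effective by Riemann--Roch. Otherwise both sides vanish.

\vspace{8pt}
\noindent{\bf Step 3.} Consider stable maps to expansions of the fibers of $\mathcal X$, with the virtual class relative to $T\times\mathbb A^1$. Over $\mathcal B$ select the open and closed part with total class $\beta_1+\beta_2$. By Step~2 it lies over $\mathcal Z$. Cap with $\ev^*v$ and push forward to the Borel--Moore homology of $\Mbar_{g,n}\times\mathcal Z$. The result is $\gamma\times[\mathcal Z]$ for some $\gamma\in H_*(\Mbar_{g,n})$, and $\gamma$ can be computed by Gysin restriction to any value of $t$.

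For $t\neq0$ we obtain a one-parameter family of K3 surfaces in which the period of $\tilde\beta$ has a simple zero. The virtual class of such a family is the reduced class~\cite[Sec.~2]{KT14}. Thus $\gamma=\Omega^S_{g,n,\tilde\beta}(v)$.

For $t=0$ we use the degeneration formula~\cite{Li02,AF16} over the base $T$.\footnote{The moduli stacks are those of the degeneration of threefolds $\mathcal X\to\mathbb A^1$, in classes contracted over $T$. Only the obstruction theory differs, being taken relative to $T$. The proof in~\cite{AF16} consists of identities of cycles on stacks of expansions and a comparison of obstruction theories by the normalization sequence of the domain. The identities are multiplied by the smooth factor $T$. The comparison is the same, with the cotangent complexes of the targets and of the double locus taken relative to $T$.} It is a sum over connected bipartite graphs $\sG$, decorated with genera, markings, curve classes and edge multiplicities $\mu_1,\dots,\mu_\ell$ with $\sum\mu_i=m$. Let $\Mbar_\sG\to\BT^\circ$ be the fiber product over $\BT^\circ$ of the spaces of relative maps at the vertices. Gluing the domains defines a map to $\Mbar_{g,n}$. Let $\varepsilon\colon\Mbar_\sG\to E^\ell$ be the difference of the evaluations at the two ends of the edges. The formula says that $\sG$ contributes, with the factor $\prod\mu_i/|\mathrm{Aut}\,\sG|$, the refined preimage of $0$ under $\varepsilon$ in the virtual class of $\Mbar_\sG|_T$.

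The contact divisor of a relative map of class $\beta_i$ lies in the linear system of $\beta_i|_E$. So $\Mbar_\sG$ maps properly to the part $Y^\circ$ over $\BT^\circ$ of the compact group
\[
Y=\Big\{(y,\chi')\in E^\ell\times\BT:\ \sum\mu_iy_i=\chi'(\lambda)\Big\}.
\]
Push $\ev^*v\cap[\Mbar_\sG]^{vir}$ forward to $\Mbar_{g,n}\times Y^\circ$ and view it as a cohomology class. Restriction to the points of $Y^\circ$ gives a locally constant function
\[
\Xi_\sG\colon Y^\circ\to H^*(\Mbar_{g,n}).
\]
By the choice of $T$, the map $Y|_T\to E^\ell$ is \'etale at $(0,\chi)$, and this is the only point over $0$. Taking the refined preimage of $0$ is therefore the same as restricting to $(0,\chi)$. We conclude that
\begin{equation}\label{eq:deg}
\Omega^S_{g,n,\tilde\beta}(v)=\sum_\sG\frac{\prod\mu_i}{|\mathrm{Aut}\,\sG|}\,\Xi_\sG(0,\chi).
\end{equation}

\vspace{8pt}
\noindent{\bf Step 4.} We average~\eqref{eq:deg} over the components of $K_\lambda$. If $k\mid\lambda$, then $\chi\mapsto\chi(\lambda/k)$ maps $K_\lambda$ onto $E[k]$. It thus vanishes on a proportion $k^{-2}$ of the components. By~\eqref{eq:div} and~\eqref{eq:fiber}, the average of the left side is $m^b$ times the coefficient of $q^h\zeta^\lambda$ in $\Phi_m$.

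On the right, $Y^\circ$ is a dense Zariski open subset of each component of $Y$. So $\Xi_\sG$ is a function on the finite group $\pi_0(Y)$. The projections of $Y$ to the connected groups $E^\ell$ and $\BT$ are surjective. Their kernels are $K_\lambda$ and
\[
K_\mu=\Big\{y\in E^\ell:\sum\mu_iy_i=0\Big\},
\]
so both kernels surject onto $\pi_0(Y)$. The average of $\Xi_\sG$ over the components of $K_\lambda$ therefore equals its average over the components of a fiber of $Y^\circ\to\BT^\circ$.

Choose $\eta_\mu\in H^{2\ell-2}(E^\ell)$ with $\int_{K_\mu}\eta_\mu=1$, independently of $h$ and $\lambda$. A fiber is a coset of $K_\mu$, and its components are translates of each other. So the last average is the push-forward to $\Mbar_{g,n}$ of
\[
\ev^*v\cdot\varepsilon^*\eta_\mu\cap[\Mbar_\sG|_{\chi'}]^{vir}
\]
for any $\chi'\in\BT^\circ$. By the K\"unneth formula this involves only ordinary relative classes of $(R,E)$.

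The last expression makes sense for all $(h,\lambda)$. Sum it against $q^h\zeta^\lambda$, with the factors in~\eqref{eq:deg}. Apart from the curve classes there are finitely many graphs, and the degrees on each side add up to $m$. By Lemma~\ref{lem:rel} the sum has coefficients in $\tJ$ for the lattice $L$, of index $m$ and weight
\[
\sum_{\text{vertices}}(2g_i-2)+2a+(2\ell-2)=2g-4+2a.
\]
It agrees with $m^b\Phi_m$ at all $\lambda$ which are not multiples of roots. Both series are periodic, and every coset of $mL$ contains such a $\lambda$. Hence they are equal, and
\[
\Phi_m\in H^*(\Mbar_{g,n})\otimes\tJ_{w,m},\qquad w=2g-4+2a.
\]

\vspace{8pt}
\noindent{\bf Step 5.} The Hecke operator of~\cite[\S4]{EZ85},
\[
(f|V_m)(\tau,\mathbf z)=m^{w-1}\sum_{kl=m}\ \sum_{c\bmod l}l^{-w}f\Big(\frac{k\tau+c}l,k\mathbf z\Big),
\]
takes the transformation laws of index $1$ to those of index $m$. It maps $\tJ_{w,1}$ to $\tJ_{w,m}$. To see this, replace $C_2$ by its modular completion $C_2+1/(8\pi\operatorname{Im}\tau)$, apply $V_m$, and take the constant term in $1/\operatorname{Im}\tau$. The coefficient of $q^h\zeta^\lambda$ in $\Phi_1|V_m$ is
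\[
\sum_{k\mid(m,h,\lambda)}k^{-2}\cdot k^{2g-3+2a}\,M_1\Big(\frac{mh-\lambda^2/2}{k^2}\Big).
\]

Let $m\geq2$ and assume~\eqref{eq:goal} for all $k<m$. In $\Psi=\Phi_m-\Phi_1|V_m$ only the terms with $k=m$ remain. So the theta coefficients of $\Psi$ with $\kappa\neq0$ vanish. Write $\Psi=\sum C_2^i\Psi_i$, where $\Psi_i$ has coefficients in $\J$. The theta coefficients of the $\Psi_i$ are modular forms of finite level, with poles at the cusps, and $C_2$ is transcendental over such forms. Therefore $\Psi_i=f_i(\tau)\theta_0$ for each $i$. But $\tau\mapsto-1/\tau$ takes $\theta_0$ to a non-zero multiple of $\sum_\kappa\theta_\kappa$. Since $m\geq2$, this forces $f_i=0$. Thus $\Psi=0$. Its coefficient of $q^{mh}\zeta^0$ gives~\eqref{eq:goal} for $k=m$.
\end{proof}

\section{Primitive classes}\label{sec:prim}

\subsection{A gluing formula}
Let $v$ be a list of classes $F$ and $\pt$ with at least four entries $F$. Split it into lists $v_I$ and $v_J$, each with at least two entries $F$. In this section all classes are summed over the genus and over the curve classes $B+hF$. The latter are counted by $q^{h-1}$ on $S$, by $q^{h-1/2}$ on $R$, and by $q^h$ on $E\times\BP^1$.

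Write $\star$ for the push-forward which glues the last marking of one factor to the first marking of the next. Two-pointed classes form an associative algebra under $\star$, with unit $[\Mbar_{0,2}]$. A superscript $t$ exchanges the two markings. We use the following series.
\begin{itemize}
\item $\rho_I,\rho_J$ are the classes of $(R,E)$ with insertions $v_I$, $v_J$ and relative insertion $\one$.
\item $\sA_I,\sA_J$ are the classes of $R$ with insertions $(v_I,F)$ and $(F,v_J)$.
\item $\sC$ is the class of $(E\times\BP^1,E)$ with a point class at the relative marking and $F$ at a second marking.
\item $\sP$ is the class of $E\times\BP^1$ with insertions $(\pt,F)$.
\end{itemize}
Both $\sC$ and $\sP$ equal the unit in genus zero, so they are invertible. For $g\geq1$ the product formula gives
\[
\sP_g=\Omega^E_g(\mathrm{pt},\one)\cdot\Omega^{\BP^1}_{g,2,1}(\mathrm{pt},\mathrm{pt})\in R^*(\Mbar_{g,2})\otimes\QMod_{2g}.
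\]

With $\CK=\sum_g\CK_g(v)$, the degeneration formula yields
\begin{equation}\label{eq:four}
\CK=\rho_I\star\rho_J,\qquad\sA_I=\rho_I\star\sC,\qquad\sA_J=\sC^t\star\rho_J,\qquad\sP=\sC^t\star\sC.
\end{equation}
The first identity is from~\cite{MPT10}; it is also the case $m=1$ of Step~4 above. For the next two, note that the relative evaluation map of $(R,E)$ is constant in degree one. For the last we use translation by $E$. It shows that the side carrying $F$ needs a point class at its relative marking. On the other side it lets us move the single point class of $E$ to the relative marking.

Eliminating the relative classes from~\eqref{eq:four}, we find
\begin{equation}\label{eq:chain}
\CK=\sA_I\star\sP^{-1}\star\sA_J.
\end{equation}
By periodicity, $\theta_{E_8}\sA_I$ is the coefficient of $s$ in $\sum_g\Omega_g(v_I,F)$, and likewise for $J$. So~\eqref{eq:chain} expresses $\CK$ through the graph sum of Proposition~\ref{prop:R} and the classes of $E$ and $\BP^1$. The form $\theta_{E_8}$ has weight $4$. Hence
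\begin{equation}\label{eq:weak}
\CK_g(v)\in R^*(\Mbar_{g,n})\otimes\QMod[\Delta^{-1}]\quad\text{has weight }2g-12+2a,
\end{equation}
where $a$ is the number of entries $\pt$. By the divisor equation, \eqref{eq:weak} also holds when $v$ has fewer than four entries $F$.

\subsection{The anomaly equation}

\begin{proof}[Proof of Theorem~\ref{thm:hae}]
First let $v$ have at least four entries $F$. A prime will denote one extra insertion $F$. Let $\delta$ be the pull-back by the map forgetting a new marking; it satisfies the Leibniz rule for $\star$.

We take the coefficient of $s$ in~\eqref{eq:haeR} for the insertions $(v_I,F)$. The operator $A$ is divisible by $s$. So the terms containing $A$ involve connected curves of degree $0$ with two insertions $F$. They vanish, since the two fibers can be chosen disjoint.

In a separating term one factor has degree $0$. Apply the ordinary degeneration formula in degree $0$ to $S$, $R$ and $E\times\BP^1$. It shows that this factor equals the corresponding class~\eqref{eq:const} of $S$ if it has an insertion $F$ or $\pt$. If its only insertion is $\one$, it equals half of that class, because the class of $E\times\BP^1$ then vanishes. So the only non-zero factor is $\Omega_1(\one)=12$. We obtain
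\[
\partial\sA_I=2\,\iota_*\delta\sA_I'+24\,j_*\big(\sA_I'\times[\Mbar_{1,1}]\big)-2\sum_{i\in I:\,v_i=\pt}\psi_i\,\sA_I|_{v_i=F},
\]
and likewise for $J$.

The classes $\Omega^E_g(\one,\dots,\one)$ vanish. So the anomaly equation for $E$ \cite[Thm.~3]{OPi18} reads $\partial\Omega^E_g(\mathrm{pt},\one)=\iota_*\Omega^E_{g-1}(\mathrm{pt},\one,\one,\one)$. Multiplying by the class of $\BP^1$ gives
\[
\partial\sP=2\,\iota_*\delta\sP'.
\]

Put $x=\sA_I\star\sP^{-1}=\rho_I\star(\sC^t)^{-1}$ and $y=\sP^{-1}\star\sA_J=\sC^{-1}\star\rho_J$. In each identity of~\eqref{eq:four}, an extra $F$ may be placed on either factor. Therefore
\[
x\star\sP'=\sA_I',\qquad\sP'\star y=\sA_J',\qquad x\star\sP'\star y=\CK'.
\]
The Leibniz rule, applied to these identities and to~\eqref{eq:chain}, gives
\begin{align*}
\delta\CK'&=\delta\sA_I'\star y-x\star\delta\sP'\star y+x\star\delta\sA_J',\\
\partial\CK&=\partial\sA_I\star y-x\star\partial\sP\star y+x\star\partial\sA_J.
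\end{align*}
Substitute the three anomaly equations into the second line. By the first line, the terms with $\iota_*$ add up to $2\iota_*\delta\CK'$. The terms with $j_*$ add up to $48j_*(\CK'\times[\Mbar_{1,1}])$. The terms with $\psi_i$ are identified by~\eqref{eq:chain}. This proves the equation.

It remains to remove an insertion $F$ at a marking $n+1$ by push-forward. For $(g,n)\neq(1,1)$ the divisor equation applies to the left side and to the two boundary terms. In the last sum, $\psi_i$ differs from the pulled-back class by the divisor where $i$ and $n+1$ lie on a rational tail. Both markings carry $F$. The restriction to this divisor vanishes. Indeed, a constant tail contributes $F^2=0$. If the other component is constant, all its insertions have positive degree and~\eqref{eq:const} is zero. So the equation descends.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prim}]
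By~\eqref{eq:weak} only the pole order remains to be checked. We may add insertions $F$, so we can assume $n\geq2$. Every series $\CK_g(v)$ is $O(q^{-1})$. By Theorem~\ref{thm:hae} and induction on $k$, the same holds for $\partial^k\CK_g(v)$ whenever all $v_i\in\{F,\pt\}$. Write $\Delta\CK_g(v)=\sum_kC_2^kf_k$, with $f_k$ modular and holomorphic away from the cusp. Descending induction on $k$ shows that each $f_k$ is regular at $q=0$. Hence $\Delta\CK_g(v)$ has coefficients in $\QMod_{2g+2a}$.
\end{proof}

\end{document}
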